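\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{prop}[theorem]{PROPOSITION}
\newtheorem{definition}[theorem]{DEFINITION}
\newtheorem{assumption}[theorem]{ASSUMPTION}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\bull}{\hfill$\Box$\medskip}
\begin{document}
\title{The Differential Cross Section Determines the Obstacle, the Fields and the Aharonov-Bohm Fluxes in Three Dimensions}
\author{Claude}
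\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation in three dimensions outside a smooth bounded obstacle of arbitrary shape that encloses magnetic fluxes, with smooth compactly supported electromagnetic potentials. We prove that the differential cross section, known on any open set of energies and directions, determines up to a translation the obstacle, the magnetic field, the electric potential, and all the fluxes modulo $2\pi$. No phase is measured, and no reference beam or auxiliary scatterer is used. We assume that the scattering length is finite and not zero. This condition is generic, and it is not needed if the electric potential is nonnegative. Thus the result is unconditional for shielded magnets, as in the experiments of Tonomura et al., and for sound-soft obstacles. For sound-soft obstacles that are small compared with the wavelength we prove that one energy is enough. The proof combines unitarity at low velocity, a study of the complex plane waves that are not scattered, and the high-velocity expansion of the scattering operator.
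\end{abstract}

\section{Introduction}

An electron that moves outside an impenetrable magnet responds to the flux inside it, although it never meets the magnetic field. This is the Aharonov-Bohm effect \cite{ab}. Tonomura et al.\ \cite{to1,to2} confirmed it with toroidal magnets. Their detector recorded an intensity, and they made the phase of the electron visible by interference with a reference wave.

Ballesteros and Weder \cite{bw} developed the scattering theory of these experiments. From the high-velocity limit of the scattering operator they recover the fields at the points that lie on a plane that misses the obstacle, and the fluxes, modulo $2\pi$, of the holes that a straight line can cross. They read this information from the phase of the scattering operator. That phase is not measured directly and, as they show, it depends on the gauge if long-range gauges are allowed. A scattering experiment measures the differential cross section $\sigma=|f|^2$, where $f$ is the scattering amplitude. Whether $\sigma$ determines the interaction is the classical phase problem of inverse scattering, see Chapter X of \cite{cs}. A translation of the scatterer does not change $\sigma$. In the Born approximation there are many more ambiguities, because $\sigma$ then gives only the modulus of the Fourier transform of the potential.

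We prove that for the exact cross section translation is the only ambiguity. More precisely, consider two systems, each made of an obstacle and of compactly supported potentials. Suppose that for one of them the electric potential is nonnegative, or the scattering length is finite and not zero. Theorem \ref{main} says that {\it if the two cross sections agree on an open set of energies and directions then, after a translation, the obstacles, the electric potentials and the magnetic fields are the same, and all the fluxes agree modulo $2\pi$.} The obstacles can be disconnected, knotted or trapping, and they can be empty. There is no symmetry or smallness condition. Theorem \ref{one} is a version at one energy, and Theorem \ref{thab} gives the consequences for the Aharonov-Bohm effect.

The proof has three parts. First, at low energy unitarity fixes the phase of $f(k,\omega,\omega')$ up to the substitution $f\to-\overline f$ and up to a factor $h(k,\omega)/h(k,\omega')$, with $h$ an unknown function of modulus one. Second, we exclude the substitution with a trace formula and a dispersion relation. Third, we prove that $h$ comes from a translation. Unitarity cannot do this, since it allows every $h$. We observe that the complex zeros of $h$ are wave vectors of plane waves that are not scattered. An energy identity then forces these zeros to form an algebraic surface, and the high-velocity expansion shows that the surface is empty. Once $f$ is known, we conclude with a theorem of Kurylev, Oksanen and Paternain \cite{kop}.

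Our results concern uniqueness, and we prove no stability estimate. We do not know if the condition on the scattering length can be removed for potentials that take negative values. We use compact support in an essential way, whereas \cite{bw} allows fields with power decay.

Sections 2 and 3 describe the direct problem. The three parts of the proof occupy Sections 4, 5 and 6. Section 7 contains the uniqueness theorems, and Section 8 deals with the Aharonov-Bohm effect.

The use of unitarity to find the phase of a small amplitude is due to Newton \cite{ne} and Martin \cite{ma}. Their equation applies to amplitudes that are symmetric in the two directions, as for central potentials, and then the factor $h$ is absent. At one energy there are ambiguities even in that case \cite{cr}. For general potentials, Klibanov \cite{kl} proved uniqueness from phaseless near-field data, and Novikov \cite{no} from cross sections measured in the presence of known auxiliary scatterers. For obstacles, see \cite{kr} for the translation invariance, \cite{maj} for convex bodies, \cite{lz} for balls, and \cite{xzz} for data produced by superpositions of two plane waves. As far as we know, uniqueness from the cross section alone was open both for general obstacles and for generic non-central potentials. For the Aharonov-Bohm inverse problem with phases see \cite{bw,eio,es,kop}.

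We end with some notation. We write $D=-i\nabla$. For $p,q\in\C^3$ the product $p\cdot q$ is bilinear, $p^2=p\cdot p$, and $e_q(x)=e^{iq\cdot x}$. The measure on $\Sp$ has total mass one. The complex sphere $Q=\{\omega\in\C^3:\omega^2=1\}$ is connected and simply connected, and a meromorphic function on $Q$ is determined by its values on $\Sp$. For a polynomial $P$ we put $P^*(p)=\overline{P(\overline p)}$. For $\theta\in\Sp$,
$$
X_\theta V(x)=\int_\R V(x+\tau\theta)\,d\tau,\qquad X_\theta A(x)=\int_\R\theta\cdot A(x+\tau\theta)\,d\tau .
$$

\section{The Obstacle, the Potentials and the Hamiltonian}

\begin{assumption}\label{sys}
The obstacle $K\subset\R^3$ is empty, or it is a compact three-dimensional submanifold with smooth boundary. Its complement $\Lambda$ is connected. The magnetic potential $A$ and the electric potential $V$ are real, they are smooth on $\overline\Lambda$, and they have bounded support.
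\end{assumption}

We call such a triple $(K,A,V)$ a {\it system}. The magnetic field is $B=\operatorname{curl}A$, and the flux through a closed curve $c\subset\Lambda$ is $\Phi(c)=\int_cA$. The exterior of a ball is simply connected. Hence, if $B$ has bounded support, $A$ can be given bounded support by a change of gauge that leaves all the fluxes unchanged. The Hamiltonian is
$$
H=(D-A)^2+V,\qquad \operatorname{Dom}H=H^2(\Lambda)\cap H^1_0(\Lambda).
$$
Solutions of $(H-k^2)u=0$ are always understood to vanish on $\partial K$. They are smooth on $\overline\Lambda$.

\begin{definition}
Two systems are gauge equivalent if $K_1=K_2$, $V_1=V_2$ and $A_2=A_1-i\gamma^{-1}\nabla\gamma$, where $\gamma$ is smooth on $\overline\Lambda$, $|\gamma|=1$, and $\gamma=1$ for large $|x|$. A system is trivial if it is gauge equivalent to $(\emptyset,0,0)$.
\end{definition}

Such a $\gamma$ exists if and only if $\Phi_2(c)-\Phi_1(c)\in2\pi\Z$ for every closed curve $c$, and in this case $B_1=B_2$.

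\section{Scattering}

\noindent{\bf 3.1 The Amplitude and the Cross Section}

For the standard facts recalled here see Chapters 3 and 4 of \cite{dz}. The resolvent $R(k)=(H-k^2)^{-1}$ continues meromorphically from $\im k>0$ to $\C$, as an operator from $L^2_{\rm comp}$ to $H^2_{\rm loc}$. It has no poles in $\R\setminus\{0\}$, and $R(k)^*=R(-k)$ there. The free resolvent $R_0(k)$ has kernel $e^{ik|x-y|}/(4\pi|x-y|)$.

Fix $r$ such that $K$ and the supports of $A,V$ lie in $\{|x|<r\}$. Take a smooth real $\chi$ with $\chi=0$ for $|x|\le r$ and $\chi=1$ for $|x|\ge r+1$, and let $Y=[-\Delta,\chi]$. Then $Y^*=-Y$, and
\begin{equation}\label{res}
\chi R(k)g=R_0(k)\big(\chi g+YR(k)g\big).
\end{equation}
If $q^2=k^2$, the function $u_q=\chi e_q-R(k)Ye_q$ solves $(H-k^2)u_q=0$. By \eqref{res},
\begin{equation}\label{out}
u_q=e_q-R_0(k)\big(\chi Y+YR(k)Y\big)e_q\quad\text{for }|x|\ge r+1 .
\end{equation}
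We define
\begin{equation}\label{amp}
\mathcal F(k;p,q)=-\frac1{4\pi}\int e^{-ip\cdot x}\big(\chi Y+YR(k)Y\big)e_q\,dx,\qquad f(k,\omega,\omega')=\mathcal F(k;k\omega,k\omega').
\end{equation}
The function $\mathcal F$ is meromorphic in $k$ and entire in $(p,q)$, so $f$ is meromorphic on $\C\times Q\times Q$. For $k>0$ and real directions $f$ is the scattering amplitude, that is, $u_{k\omega'}(\rho\omega)-e_{k\omega'}(\rho\omega)=f(k,\omega,\omega')e^{ik\rho}/\rho+O(\rho^{-2})$. The {\it differential cross section}
$$
\sigma(k,\omega,\omega')=|f(k,\omega,\omega')|^2
$$
is real analytic on $(0,\infty)\times\Sp\times\Sp$. Gauge equivalent systems have the same amplitude. Translation of a system by $y$ multiplies $f$ by $e^{-iky\cdot(\omega-\omega')}$.

Let $F(k)$ be the operator in $L^2(\Sp)$ with kernel $f(k,\cdot,\cdot)$. The scattering matrix $S(k)=I+2ikF(k)$ is unitary for $k>0$. This gives
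\begin{equation}\label{uni}
f(k,\omega,\omega')-\overline{f(k,\omega',\omega)}=2ik\int f(k,\omega,\eta)\overline{f(k,\omega',\eta)}\,d\eta .
\end{equation}
The scattering operator is $S=W_+^*W_-$, where $W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}\chi e^{it\Delta}$. After Fourier transform it acts as $S(k)$ on the sphere of radius $k$. For real arguments and $k\neq0$ we also have
\begin{equation}\label{sym}
f(-k,-\omega,-\omega')=\overline{f(k,\omega',\omega)} .
\end{equation}
This follows from \eqref{amp}, because $R(k)^*=R(-k)$ and because $\chi Y+Y\chi=[-\Delta,\chi^2-1]$ has zero matrix elements between plane waves of equal energy.

We use Rellich's lemma in the following form, which follows by expansion in spherical harmonics. If $k\in\C\setminus\{0\}$, $g$ is supported in $\{|x|\le\rho\}$ and $\hat g(k\omega)=0$ for all $\omega\in\Sp$, then $R_0(k)g=0$ for $|x|>\rho$.

\begin{definition}
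A vector $q\in\C^3$ is invisible for a system if $(H-q^2)u=0$ has a solution with $u=e_q$ for large $|x|$.
\end{definition}

By \eqref{out} and Rellich's lemma, if $k\ne0$ is not a pole of $R$, $\omega'\in Q$ and $f(k,\cdot,\omega')\equiv0$, then $k\omega'$ is invisible.

\medskip\noindent{\bf 3.2 The Scattering Length}

We say that the scattering length is {\it finite} if zero is the only solution of $H\psi=0$ that tends to zero at infinity. Then $R(k)$ is holomorphic at $k=0$, since by \eqref{res} the leading coefficient at a pole would produce such a solution. In this case $\psi=\chi-R(0)Y1$ satisfies $H\psi=0$ and $\psi=1-a/|x|+O(|x|^{-2})$. The number $a=-\mathcal F(0;0,0)$ is the {\it scattering length}, and $f(0,\omega,\omega')=-a$. By Green's formula,
\begin{equation}\label{len}
4\pi a=\int_\Lambda\big(|(D-A)\psi|^2+V|\psi|^2\big)\,dx .
\end{equation}

\begin{assumption}\label{nz}
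The scattering length is finite and different from zero.
\end{assumption}

\begin{lemma}\label{pos}
Every nontrivial system with $V\ge0$ satisfies Assumption \ref{nz}.
\end{lemma}

\pf If $H\psi=0$ and $\psi\to0$ at infinity, Green's formula gives $(D-A)\psi=0$. Then $|\psi|$ is constant, and $\psi=0$. So $a$ is finite. If $a=0$, the same argument applied to \eqref{len} gives $|\psi|=1$. Then $K=\emptyset$, $V=0$ and $A=-i\psi^{-1}\nabla\psi$, with $\psi=1$ for large $|x|$. \bull

\begin{remark}
Assumption \ref{nz} is generic. It is stable under small perturbations of $V$ supported in a fixed ball. Moreover, take $0\le\rho\in C_0^\infty(\R^3)$ with $\rho=1$ for $|x|\le r$. By Lemma \ref{pos} the system $(K,A,V+c\rho)$ satisfies the assumption for large $c$. By the analytic Fredholm theorem its scattering length is meromorphic in $c$, and the assumption holds for all real $c$ outside a discrete set.
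\end{remark}

\noindent{\bf 3.3 High-Velocity Estimates}

Let $K_*\supset K$ be compact and convex, or empty, and put $\Omega_\theta=\{x:(x+\R\theta)\cap K_*=\emptyset\}$. The first two terms of the next expansion correspond to the Reconstruction Formulae I and II of \cite{bw}. The method is that of Enss and Weder \cite{ew}.

\begin{lemma}\label{hv}
There is a formal series $s=\sum_{l\ge0}v^{-l}s_l$ of differential operators on $\Omega_\theta$ such that, for $\phi,\psi\in C_0^\infty(\Omega_\theta)$ and every $N$,
$$
\big(Se^{iv\theta\cdot x}\phi,e^{iv\theta\cdot x}\psi\big)=\sum_{l<N}v^{-l}(s_l\phi,\psi)+O(v^{-N}),\qquad v\to+\infty .
$$
The series depends only on $A$ and $V$ outside $K_*$. It does not change if we add to $A$, outside $K_*$, the gradient of a function that vanishes for large $|x|$. Furthermore,
$$
s_0=e^{iX_\theta A},\qquad s_1=s_1^A-\tfrac i2e^{iX_\theta A}X_\theta V,
$$
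where $s_1^A$ is independent of $V$ and vanishes if $A=0$.
\end{lemma}

\pf We have $e^{-iv\theta\cdot x}He^{iv\theta\cdot x}=v^2+2vL$, with $L=\theta\cdot(D-A)+H/(2v)$. Let $L_0=\theta\cdot D+D^2/(2v)$, and fix $T$ large in terms of $r$ and the supports of $\phi,\psi$. For $|\tau|\ge T$ the $H^1$ norm of $e^{-i\tau L_0}\phi$ on $\{|x|\le r+1\}$ is $O(v^{-N}|\tau|^{-3/2})$ for every $N$. For momenta below $v/2$ this follows by non-stationary phase. The rest of $\phi$ is $O(v^{-\infty})$ in the Schwartz space, and we apply the dispersive estimate to it. The same holds for $\psi$. By Cook's argument our matrix element is
$$
\big(e^{-2iTL}\chi e^{iTL_0}\phi,\ \chi e^{-iTL_0}\psi\big)+O(v^{-N}).
$$
The equation $i\partial_\tau w=Lw$ is $(\partial_\tau+\theta\cdot\nabla-i\theta\cdot A)w=-\frac i{2v}Hw$. We solve it, and the free equation, in powers of $1/v$ by integration along the lines of direction $\theta$. Every term is supported in the translate by $\tau\theta$ of the initial support, so it stays away from $K_*$. Duhamel's formula bounds the error after $N$ terms by $Cv^{-N}$ on bounded intervals of $\tau$. Composing the three evolutions we obtain the series, and its properties are read from the transport equations. \bull

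\begin{lemma}\label{xr}
Let $A,V$ be smooth on $\R^3$ with compact support.
\begin{enumerate}
\item If $e^{iX_\theta A}=1$ on $\Omega_\theta$ for a dense set of $\theta$, then outside $K_*$ the potential $A$ is the gradient of a function that vanishes for large $|x|$.
\item If $V$ has integral zero over every plane that misses $K_*$, then $V=0$ outside $K_*$.
\end{enumerate}
\end{lemma}

\pf The second statement is Helgason's support theorem \cite{he}. For the first we argue as in Section 6 of \cite{bw}. By continuity $X_\theta A=0$ on every $\Omega_\theta$. Let $\Pi$ be a plane that misses $K_*$, with normal $n$. Differentiating within $\Pi$ we see that all the line integrals of $n\cdot B$ in $\Pi$ vanish, so $n\cdot B=0$ on $\Pi$. Each point outside $K_*$ lies on three such planes with independent normals. Hence $B=0$ in the simply connected set $\R^3\setminus K_*$. \bull

The lemma applies to the potentials of a system, since they extend smoothly to $\R^3$.

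\section{Low-Velocity Estimates. The Phase of the Amplitude}

The next lemma extends the contraction argument of Newton and Martin \cite{ne,ma} to kernels that are not symmetric.

\begin{lemma}\label{phase}
There is an absolute constant $\varepsilon>0$ with the following property. Let $k>0$ and $c\in\R\setminus\{0\}$ satisfy $k|c|\le\varepsilon$. Let $f_1,f_2$ be continuous functions on $\Sp\times\Sp$ that satisfy \eqref{uni}, with $|f_1|=|f_2|$ and $|f_j-c|\le\varepsilon|c|$. Then
$$
f_2(\omega,\omega')=h(\omega)f_1(\omega,\omega')h(\omega')^{-1}
$$
for a continuous function $h$ of modulus one.
\end{lemma}

\pf All constants in this proof are absolute. Write $f_2=e^{i(\alpha+\beta)}f_1$, where $\alpha,\beta$ are real, continuous and $O(\varepsilon)$, $\alpha$ is antisymmetric and $\beta$ is symmetric. Let $\varphi(\omega)=\int\alpha(\omega,\eta)d\eta$, and note that $\int\varphi=0$. Multiplication of $f_2$ by $e^{-i\varphi(\omega)+i\varphi(\omega')}$ preserves \eqref{uni}. So we may assume that
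\begin{equation}\label{norm}
\int\alpha(\omega,\eta)\,d\eta=0 .
\end{equation}
Put $\delta=\|\alpha\|_\infty+\|\beta\|_\infty=O(\varepsilon)$. We prove that $\delta=0$.

Denote $f_j^\dagger(\omega,\omega')=\overline{f_j(\omega',\omega)}$, and write \eqref{uni} as $f_j-f_j^\dagger=2ikM_j$. Since $f_2^\dagger=e^{i(\alpha-\beta)}f_1^\dagger$, the two equations give
\begin{equation}\label{key}
\cos\beta+W\sin\beta=e^{-i\alpha}\frac{M_2}{M_1},\qquad W:=\frac{f_1+f_1^\dagger}{2kM_1}=\frac{1+O(\varepsilon)}{kc}.
\end{equation}
Let $\mu=(\alpha+\beta)(\omega,\eta)-(\alpha+\beta)(\omega',\eta)$. By \eqref{norm},
$$
M_2-M_1=\int(e^{i\mu}-1)f_1(\omega,\eta)\overline{f_1(\omega',\eta)}\,d\eta=c^2\Big(i\int\mu\,d\eta+O(\varepsilon\delta)\Big)=c^2\,O(\|\beta\|_\infty+\varepsilon\delta).
$$
Hence \eqref{key} becomes
$$
W\sin\beta=-i\alpha+O(\|\beta\|_\infty+\varepsilon\delta).
$$
Taking absolute values we get $|W\sin\beta|\le C\delta$, and so $\|\beta\|_\infty\le C\varepsilon\delta$. As $|\im W|\le C\varepsilon|W|$, the imaginary part gives $\|\alpha\|_\infty\le C\varepsilon\delta$. Thus $\delta\le C\varepsilon\delta$, and $\delta=0$ if $\varepsilon$ is small. \bull

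From here to the end of Section 6 we consider two systems with $\sigma_1\equiv\sigma_2$. We suppose that the first one satisfies Assumption \ref{nz}, and we denote its scattering length by $a$.

\begin{prop}\label{alt}
One of the following identities holds for all small $k>0$ and all $\omega,\omega'\in\Sp$, with $|h|=1$:
\begin{align}
f_2(k,\omega,\omega')&=h(k,\omega)f_1(k,\omega,\omega')h(k,\omega')^{-1},\label{plus}\\
-\overline{f_2(k,\omega,\omega')}&=h(k,\omega)f_1(k,\omega,\omega')h(k,\omega')^{-1}.\label{minus}
\end{align}
Moreover, $F_2(k)$ is holomorphic at $k=0$.
\end{prop}

\pf By \eqref{amp}, the Laurent coefficients of $f_2$ at $k=0$ are polynomials in $(\omega,\omega')$. Since $|f_2|\to|a|$ as $k\downarrow0$, there are no negative powers, and $f_2(0,\cdot,\cdot)$ is a polynomial of constant modulus. On a great circle in either variable it is a trigonometric polynomial of constant modulus, hence a monomial. Its winding number is zero because the circle is contractible in $\Sp$. Thus $f_2(0,\cdot,\cdot)$ is constant. By \eqref{uni} the constant is real, so it is $-a$ or $a$. In the first case we apply Lemma \ref{phase}, with $c=-a$, to $f_1$ and $f_2$. In the second case we apply it to $f_1$ and $-\overline{f_2}$, which also satisfies \eqref{uni}. \bull

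\section{The Sign of the Scattering Length}

A point interaction has amplitude $-a/(1+ika)$, and the values $a$ and $-a$ give the same cross section at all energies. So \eqref{minus} is compatible with unitarity and analyticity. We prove that it does not occur for our systems. Step 1 below is in the spirit of the proofs of existence of resonances in \cite{me,sz}, and Step 2 uses a form of the forward dispersion relation \cite{kh}.

Let $\vartheta(t)=\tr(e^{-tH}\oplus0-e^{t\Delta})$, where $0$ acts in $L^2(K)$. We need two known facts. The first is the Birman-Krein formula for compactly supported perturbations (\cite{ch}, see also Chapter 3 of \cite{dz}),
\begin{equation}\label{bk}
\vartheta(t)=\frac1{2\pi i}\int_0^\infty e^{-tk^2}\frac d{dk}\log\det S(k)\,dk+\sum_{E<0}e^{-tE}+m .
\end{equation}
The sum is over the finitely many negative eigenvalues, and the constant $m\ge0$ is the contribution of zero energy. The second fact is the local expansion of the heat trace as $t\downarrow0$ \cite{gi},
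\begin{equation}\label{heat}
\vartheta(t)=-(4\pi t)^{-3/2}\operatorname{vol}K+O(t^{-1}),\qquad\text{and}\qquad\vartheta(t)=c\,t^{-1/2}+O(t^{1/2})\ \text{ if }K=\emptyset .
\end{equation}

\begin{prop}\label{sign}
The alternative \eqref{minus} is impossible.
\end{prop}

\pf Suppose that it holds. Put $\tau_j(k)=\tr F_j(k)=\int f_j(k,\omega,\omega)d\omega$ and $d_j(k)=\det S_j(k)$. By \eqref{minus}, unitarity and analytic continuation,
\begin{equation}\label{refl}
\tau_1(k)=-\overline{\tau_2(\overline k)},\qquad d_1(k)=\overline{d_2(\overline k)},\qquad d_1(k)d_2(k)=1 .
\end{equation}

\noindent Step 1. We add the formulae \eqref{bk} for the two systems. The integrals cancel, so $\vartheta_1+\vartheta_2$ has a finite limit as $t\downarrow0$, and this limit is at least the total number of negative eigenvalues. By the first expansion in \eqref{heat}, $K_1=K_2=\emptyset$. By the second, the limit is zero. Hence $H_1,H_2\ge0$, and $F_1,F_2$ have no poles in $\im k\ge0$. By \eqref{refl} the functions $\tau_j,d_j$ are entire, and $d_1$ has no zeros.

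\noindent Step 2. We prove that $\tau_1$ is a polynomial of degree at most two, and that $\log d_1$ is a polynomial of degree at most three.

Let $H$ be either Hamiltonian, and let $\kappa=\im k>0$. Then $R(k)=\int_0^\infty e^{ikt}U(t)dt$, where $U(t)=\sin(t\sqrt H)/\sqrt H$. We have $\|U(t)\|\le t$, and the kernel of $U(t)$ is supported in $|x-y|\le t$. Let $\phi,\psi$ be smooth, of norm one, and supported in $\{|x|\le r+1\}$, and let $\omega\in\Sp$. The entire function
$$
z\mapsto\big(e^{z\omega\cdot x}U(t)e^{-z\omega\cdot x}\phi,\psi\big)
$$
has exponential type at most $\ell=\min(t,2r+2)$, and it is bounded by $t$ on the imaginary axis. By the Phragm\'en-Lindel\"of theorem it is bounded by $te^{\kappa\ell}$ at $z=\kappa$. Integrating in $t$,
$$
\big|\big(e^{\kappa\omega\cdot x}R(k)e^{-\kappa\omega\cdot x}\phi,\psi\big)\big|\le C(1+\kappa^{-2}).
$$
As $Y$ has order one, \eqref{amp} gives $|f(k,\omega,\omega)|\le C(1+|k|)^2(1+\kappa^{-2})$.

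Next, replace $e^{-ik\omega\cdot x}$ in \eqref{amp} by its Taylor polynomial of degree $n$. This approximates $F(k)$ by an operator of rank at most $(n+1)^2$. Since $\|R(k)\|\le\kappa^{-2}$, the error is at most $Ce^{C|k|-n}(1+\kappa^{-2})$. Hence the $l$-th singular value of $S(k)-I$ is at most $e^{E-\sqrt l}$, with $E=C(1+|k|)+\log(1+\kappa^{-2})$. It follows that
$$
\log|\det S(k)|\le\sum_l\log(1+e^{E-\sqrt l})\le CE^3 .
$$
By \eqref{refl} these bounds for $\tau_1$ and $d_1$ hold in both half-planes, with $\kappa=|\im k|$. The functions $\log|\tau_1|$ and $\log|d_1|$ are subharmonic. Averaging over discs of radius one we obtain $|\tau_1|\le C(1+|k|)^2$ and $\log|d_1|\le C(1+|k|)^3$ on $\C$. This proves the claim.

\noindent Step 3. For small $k>0$ let $e^{2i\delta_l}$, $l\ge0$, be the eigenvalues of $S_1(k)$, with $\delta_l$ small and $|\delta_0|$ the largest. Then
$$
k\tau_1=\sum_l\sin\delta_l\cos\delta_l+i\sum_l\sin^2\delta_l,\qquad\log d_1=2i\sum_l\delta_l .
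$$
The kernel $f_1$ differs by $O(k^2)$ from the kernel of rank one $\mathcal F_1(k;k\omega,0)\mathcal F_1(k;0,k\omega')/\mathcal F_1(k;0,0)$. Since $F_1(k)$ is normal, we get $\delta_0=-ak+O(k^2)$ and $\sum_{l\ge1}\sin^2\delta_l=O(k^6)$. By \eqref{sym} the polynomial $\im\tau_1$ is odd on $\R$, so it is linear. Therefore $\sum_l\sin^2\delta_l=a^2k^2$, and $\sin\delta_0=-ak+O(k^5)$. Now
$$
\delta-\sin\delta\cos\delta=\tfrac23\sin^3\delta+\tfrac15\sin^5\delta+O(\delta^7),
$$
and so
$$
\frac1{2i}\log d_1-k\re\tau_1=\sum_l(\delta_l-\sin\delta_l\cos\delta_l)=-\tfrac23a^3k^3-\tfrac15a^5k^5+O(k^7).
$$
By Step 2 the left side is a polynomial of degree at most three. Hence $a=0$, a contradiction. \bull

\section{Invisible Plane Waves}

We now know that \eqref{plus} holds. In this section we prove that $h$ comes from a translation.

\medskip\noindent{\bf 6.1 Two Lemmas}

\begin{lemma}\label{inv}
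For every nontrivial system there are a nonempty open set $\Theta\subset\Sp$ and a number $\rho$ such that $\lambda\theta$ is not invisible if $\theta\in\Theta$, $\lambda\in\C\setminus\R$ and $|\lambda|\ge\rho$.
\end{lemma}

\pf We choose $\theta_0\in\Sp$ as follows. If $K\ne\emptyset$ it is arbitrary. If $K=\emptyset$ and $B\not\equiv0$ we require that $e^{iX_{\theta_0}A}\not\equiv1$. In the remaining case we take the gauge $A=0$, and we require that $X_{\theta_0}V\not\equiv0$. This is possible by Lemma \ref{xr}.

If the lemma is false, there is a sequence of invisible vectors $\lambda\theta$ with $\theta\to\theta_0$, $\lambda\notin\R$ and $|\lambda|\to\infty$. Write the corresponding solutions as $e_{\lambda\theta}w$. By analyticity $w=1$ for $|x|\ge r$, and
\begin{equation}\label{weq}
Hw+2\lambda\,\theta\cdot(D-A)w=0 .
\end{equation}
Multiply by $\overline w$ and integrate over $G=\Lambda\cap\{|x|<r+1\}$:
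$$
\int_G\big(|(D-A)w|^2+V|w|^2\big)+2\lambda\int_G\overline w\,\theta\cdot(D-A)w=0 .
$$
The second integral is real, because $\int_G\theta\cdot\nabla|w|^2=0$. As $\lambda$ is not real, both integrals vanish. Hence $\|w\|_{H^1(G)}\le C\|w\|_{L^2(G)}$, with $C$ independent of $\lambda$.

A subsequence of $w/\|w\|_{L^2(G)}$ converges, weakly in $H^1(G)$ and strongly in $L^2(G)$, to a function $w_\infty\ne0$. It vanishes on $\partial K$, and it equals a constant $c\ge0$ for $|x|\ge r$. Dividing \eqref{weq} by $\lambda$ we get $\theta_0\cdot(D-A)w_\infty=0$. Extend $w_\infty$ by zero to $K$ and by $c$ to $|x|\ge r+1$. The extension is in $H^1_{\rm loc}(\R^3)$, and its modulus is constant on almost every line of direction $\theta_0$. Thus $|w_\infty|=c>0$ almost everywhere. It follows that $K=\emptyset$ and $e^{iX_{\theta_0}A}\equiv1$.

So we are in the third case, $A=0$, and $w\to1$ in $L^2(G)$. Take $\varphi_0\in C^\infty(\R^3)$ and integrate \eqref{weq} against $\varphi(x)=\varphi_0(x-(\theta\cdot x)\theta)$. The term with $\lambda$ drops out, and we obtain $\int Vw\varphi=\int(w-1)\Delta\varphi\to0$. As $\varphi_0$ is arbitrary, $X_{\theta_0}V\equiv0$, a contradiction. \bull

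\begin{lemma}\label{expo}
Let $g_1,g_2,\Psi$ be holomorphic on $Q$, with $g_2=e^{i\Psi}g_1\not\equiv0$ and $|g_j(\omega)|\le C_1e^{T|\omega|}$. Then $\Psi(\omega)=c+y\cdot\omega$, where $y\in\C^3$, $|y|\le CT$, and $C$ is absolute.
\end{lemma}

\pf Let $\omega\in\Sp$ with $g_1(\omega)\ne0$, and let $\nu\in\C^3$ satisfy $\nu^2=\nu\cdot\omega=0$. The complex line $\omega+\zeta\nu$ lies in $Q$. On it $g_1,g_2$ are nonzero entire functions of exponential type at most $T|\nu|$. By Hadamard's theorem $\Psi$ is affine in $\zeta$. The indicator functions of $g_1,g_2$ take values in $[-T|\nu|,T|\nu|]$, so the slope has modulus at most $2T|\nu|$.

By continuity both conclusions hold for all $\omega\in\Sp$. The first one says that the Hessian of $\Psi$ on $\Sp$ vanishes on the two null directions, that is, that its traceless part is zero. By Bochner's identity $\Psi$ then contains only spherical harmonics of degrees zero and one. The second one gives $|y\cdot\nu|\le2T|\nu|$ for all $\nu$ with $\nu^2=0$, and these vectors span $\C^3$. \bull

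\noindent{\bf 6.2 Reduction to a Rational Factor}

\begin{prop}\label{rat}
After a translation of the first system, there is a polynomial $P\not\equiv0$ on $\C^3$ such that
\begin{equation}\label{pid}
P^*(k\omega)P(k\omega')\,f_2(k,\omega,\omega')=P(k\omega)P^*(k\omega')\,f_1(k,\omega,\omega').
\end{equation}
If $P$ is not constant, then $P/P^*$ is not invariant under rotations, and each of the two systems has an invisible vector.
\end{prop}

\pf Step 1. Fix $\omega_0\in\Sp$. In \eqref{plus} we may take $h(k,\omega)=f_2(k,\omega,\omega_0)/f_1(k,\omega,\omega_0)$, which is meromorphic on $\C\times Q$. By analytic continuation \eqref{plus} holds on $\C\times Q\times Q$, and
\begin{equation}\label{mod}
h(k,\omega)\,\overline{h(\overline k,\overline\omega)}=1 .
\end{equation}
By \eqref{sym} and \eqref{mod}, the quotient $f_2/f_1=h(k,\omega)/h(k,\omega')$ is unchanged if we reverse the signs of $k,\omega,\omega'$. So $h(-k,-\omega)/h(k,\omega)$ depends only on $k$.

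Remove from the divisor of $h$ its components of the form $\{k\}\times Q$. The rest is invariant under $(k,\omega)\to(-k,-\omega)$. Hence it descends, by the double covering $p=k\omega$, to a divisor $Z_+-Z_-$ on $\{p\in\C^3:p^2\ne0\}$. Here $Z_+$ and $Z_-$ are effective, they have no common component, and no component is a quadric $p^2={\rm const}$. By \eqref{mod}, $Z_-=\overline{Z_+}$.

These divisors extend to $\C^3$. Indeed, multiply $\mathcal F_2(k;p,k\omega_0)$ by a nonzero entire function of $k$ to obtain an entire function $g(k,p)$. The product $g(k,p)g(-k,p)$, with $k^2=p^2$, is a nonzero entire function of $p$ that vanishes on $Z_+$. So the components of $Z_+$ are restrictions of components of its zero set.

Let $\mathcal E$ be the discrete set of those $k$ such that one of $\pm k$ is zero, or a pole of $R_1$ or $R_2$, or a point where one of the functions $f_j(\cdot,\cdot,\omega_0)$ vanishes for all $\omega$. Let $\Sigma$ be the union of $Z_+\cap Z_-$ and of the sets $Z_\pm\cap\{p^2=k^2\}$, $k\in\mathcal E$. It is a countable union of analytic sets of dimension at most one, and it contains the real points of $Z_\pm$. If $k\omega'\in Z_+\setminus\Sigma$, then $h(k,\omega')=0$, and \eqref{plus} gives $f_1(k,\cdot,\omega')\equiv0$. Thus {\it the points of $Z_+\setminus\Sigma$ are invisible for the first system}. In the same way the points of $Z_-\setminus\Sigma$ are invisible for the second.

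\noindent Step 2. We prove that $Z_+$ is algebraic. The image of $\Sigma\setminus\{0\}$ in the complex projective plane is a countable union of points and complex curves, and it meets the real projective plane in a set of measure zero. So for almost every $\theta\in\Sp$ the line $\C\theta$ misses $\Sigma\setminus\{0\}$. The first system is nontrivial, as $a\ne0$. By Lemma \ref{inv},
\begin{equation}\label{bdd}
\lambda\theta\in Z_+\ \Longrightarrow\ |\lambda|<\rho,\qquad\text{for almost every }\theta\in\Theta .
\end{equation}
Rotate the coordinates so that $(0,0,1)$ is one of these directions. Let $b$ be an entire function with divisor $Z_+$. For $z$ in a small ball $\{|z|<\epsilon\}\subset\C^2$, the function $\lambda\mapsto b(\lambda z,\lambda)$ has no zeros on $|\lambda|=2\rho$. Divide it by the monic polynomial formed with its zeros in $|\lambda|<2\rho$. The quotient $\tilde b(z,\lambda)$ is holomorphic on $\{|z|<\epsilon\}\times\C$.

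Let $\varrho(z)\in(2\rho,\infty]$ be the least modulus of a zero of $\tilde b(z,\cdot)$. The set $\{\tilde b\ne0\}$ is pseudoconvex. By Hartogs' theorem on the distance to the boundary in a fixed direction, $-\log\varrho$ is plurisubharmonic or identically $-\infty$ (see Section 2.6 of \cite{ho}). By \eqref{bdd}, $\varrho(z)=\infty$ for almost every real $z$, and then for every real $z$ by Hurwitz's theorem. A ball of $\R^2$ is not pluripolar in $\C^2$. Therefore $\varrho\equiv\infty$.

Write $p=(p',p_3)$. We have shown that $|p_3|<2\rho$ on $Z_+\cap\{|p'|<\epsilon|p_3|\}$. Hence $|p_3|\le C(1+|p'|)$ on all of $Z_+$. It follows that $b(p',\cdot)$ has a fixed finite number of zeros, and that their elementary symmetric functions are entire in $p'$ and of polynomial growth. They are polynomials, so $Z_+$ is the divisor of a polynomial $P$, and $Z_-$ is the divisor of $P^*$.

If $P$ is not constant, the sets $Z_\pm\setminus\Sigma$ are not empty, and both systems have invisible vectors. Also, $P/P^*$ is then not invariant under rotations, because $Z_+$ does not consist of quadrics $p^2={\rm const}$.

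\noindent Step 3. The divisor of $\tilde h(k,\omega)=h(k,\omega)P^*(k\omega)/P(k\omega)$ has only components of the form $\{k\}\times Q$. As $Q$ is simply connected, $\tilde h(k,\omega)/\tilde h(k,\omega_0)=e^{i\Psi(k,\omega)}$, with $\Psi$ holomorphic on $(\C\setminus\{0\})\times Q$ and $\Psi(k,\omega_0)=0$. For $k\notin\mathcal E$ we apply Lemma \ref{expo} to $P(k\omega)f_1(k,\omega,\omega_0)$ and to a constant multiple of $P^*(k\omega)f_2(k,\omega,\omega_0)$. By \eqref{amp} we can take $T=(r+2)|k|$. Thus
$$
\Psi(k,\omega)=-k\,y(k)\cdot(\omega-\omega_0),
$$
where $y$ is holomorphic and bounded on $\C\setminus\{0\}$. By Liouville's theorem $y$ is constant, and by \eqref{mod} it is real. Translating the first system by $y$ we obtain \eqref{pid}. \bull

\noindent{\bf 6.3 Elimination of the Rational Factor}

\begin{prop}\label{const}
The polynomial $P$ is constant. Consequently, $f_1=f_2$ after a translation.
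\end{prop}

\pf Suppose that $P$ is not constant. Let $K_*$ be the convex hull of $K_1\cup K_2$, and let $s^{(1)},s^{(2)}$ be the series of Lemma \ref{hv}. By \eqref{pid}, for test functions $\phi,\psi$,
$$
\big(S_2P(D)\phi,P(D)\psi\big)=\big(S_1P^*(D)\phi,P^*(D)\psi\big).
$$
Differential operators do not enlarge supports, so we can apply Lemma \ref{hv} to both sides. Let $P_0$ be the homogeneous part of $P$ of highest degree. For the dense set of $\theta$ with $P_0(\theta)\ne0$, the operators $P(v\theta+D)$ and $P^*(v\theta+D)$ are invertible as formal series in $1/v$, and we obtain
\begin{equation}\label{conj}
s^{(2)}=J\,s^{(1)}J^{-1},\qquad J=\frac P{P^*}(v\theta+D).
\end{equation}
For large $p$ in a cone around $\theta$ we have $P/P^*=\exp(i\sum_{l\ge0}\varphi_l)$, with $\varphi_l$ homogeneous of degree $-l$. The gradients $\nabla\varphi_l$ are rational functions that do not depend on the cone.

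\noindent Step 1. The term of order zero in \eqref{conj} is $e^{iX_\theta A_1}=e^{iX_\theta A_2}$. By Lemmas \ref{xr} and \ref{hv} we may compute both series with the same magnetic potential $A$ outside $K_*$. The term of order $1/v$ is then
\begin{equation}\label{first}
\tfrac12X_\theta(V_1-V_2)=\nabla\varphi_0(\theta)\cdot\nabla X_\theta A=\nabla\varphi_0(\theta)\cdot\Big(\theta\times\int_\R B(x+\tau\theta)\,d\tau\Big)\quad\text{on }\Omega_\theta .
\end{equation}
Write $e^{i\varphi_0}=P_0/P_0^*$ in lowest terms. The numerator and the denominator have the same real zeros, and they have only finitely many common zeros in the projective plane. So $\nabla\varphi_0$ is smooth outside finitely many directions, and \eqref{first} holds for all the other directions by continuity.

Let $\Pi$ be a plane that misses $K_*$ and is parallel to none of the exceptional directions. Put $b_\Pi=\int_\Pi B$. Integrating \eqref{first} over the lines of direction $\theta$ that fill $\Pi$, we get
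$$
\tfrac12\int_\Pi(V_1-V_2)=\nabla\varphi_0(\theta)\cdot(\theta\times b_\Pi)\qquad\text{for every }\theta\text{ parallel to }\Pi .
$$
By Stokes' theorem the normal component of $b_\Pi$ is zero. Hence we can choose $\theta$ with $\theta\times b_\Pi=0$, and $\int_\Pi(V_1-V_2)=0$. By continuity and Lemma \ref{xr}, $V_1=V_2=:V$ outside $K_*$.

\noindent Step 2. It follows that $s^{(1)}=s^{(2)}=:s$. By \eqref{conj} this series commutes with $J$, and so with its formal logarithm $i\sum_l\varphi_l(v\theta+D)$. Since $S$ commutes with $\Delta$, it also commutes with every power of $|v\theta+D|$. As $P/P^*$ is not invariant under rotations, there is a least $n$ with $p\times\nabla\varphi_n\not\equiv0$. The terms with $l<n$ are radial. Therefore
\begin{equation}\label{comm}
\big[\,\nabla\varphi_n(\theta)\cdot D+O(v^{-1}),\ s\,\big]=0 .
\end{equation}
The leading term says that $e^{iX_\theta A}$ is locally constant on $\Omega_\theta$ in the direction $\nabla\varphi_n(\theta)$. For a dense set of $\theta$ this direction is not parallel to $\theta$. By convexity of $K_*$, from any point of $\Omega_\theta$ one of the two half-lines of directions $\pm\nabla\varphi_n(\theta)$ stays in $\Omega_\theta$. Far along it $X_\theta A=0$. Hence $e^{iX_\theta A}=1$ on $\Omega_\theta$, and by Lemma \ref{xr} we may take $A=0$ outside $K_*$. Then $s=1-\frac i{2v}X_\theta V+O(v^{-2})$. The same argument applied to \eqref{comm} gives $X_\theta V=0$ on $\Omega_\theta$, and so $V=0$ outside $K_*$.

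\noindent Step 3. If $K_*=\emptyset$ the first system is trivial, contrary to $a\ne0$. Otherwise let $x_0$ be an extreme point of $K_*$. It belongs to $\partial K_j$ for some $j$. By Proposition \ref{rat} the system $j$ has an invisible vector $q$, with a solution $u$. Outside $K_*$ this system is free up to a gauge, so by analyticity $|u|=|e_q|$ there. Letting $x\to x_0$ from outside $K_*$ we obtain $u(x_0)\ne0$. This contradicts the Dirichlet condition. \bull

\section{Determination of the Obstacle, the Fields and the Fluxes}

It is known that the amplitude, with its phase and at all energies, determines the system. We include the reduction to the following result, which is proved by Belishev's boundary control method.

\medskip\noindent{\bf Theorem 1.1 of \cite{kop}.} {\it For $j=1,2$ let $M_j$ be a smooth compact connected Riemannian manifold with boundary, with a Hermitian bundle, a Hermitian connection $\nabla_j$ and a symmetric potential $V_j$. Let $\Gamma_j\subset\partial M_j$ be open, and let $T>\max_x\operatorname{dist}(x,\Gamma_j)$. Consider the Dirichlet-to-Neumann maps of $\partial_t^2+\nabla_j^*\nabla_j+V_j$, with data supported and measured on $(0,2T)\times\Gamma_j$. If a Hermitian isomorphism between the bundles over $\Gamma_1$ and $\Gamma_2$ intertwines these maps, then it extends to a Hermitian bundle isomorphism that covers an isometry $M_1\to M_2$ and identifies the connections and the potentials.}

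\begin{prop}\label{bc}
Two systems with $f_1=f_2$ are gauge equivalent.
\end{prop}

\pf Take the same $r$ for both systems. Let $M_j=\overline{\Lambda_j}\cap\{|x|\le r+2\}$ and $\Gamma=\{|x|=r+2\}$. Let $k>0$ be such that $k^2$ is not a Dirichlet eigenvalue of $H_j$ in $M_j$, $j=1,2$. By Rellich's lemma, for $q\in k\Sp$ the solutions $u_{1,q}$ and $u_{2,q}$ agree near $\Gamma$.

Their traces span a dense subspace of $L^2(\Gamma)$. Indeed, let $g$ be orthogonal to them, and put $w=R_1(-k)(g\delta_\Gamma)$. By \eqref{res}, $\chi w=R_0(-k)(g\delta_\Gamma+Yw)$, and $(g\delta_\Gamma+Yw,e_q)=(g,u_{1,q})_{L^2(\Gamma)}=0$. So $w=0$ outside $\Gamma$. As $w\in H^1_{\rm loc}$, it solves the homogeneous Dirichlet problem in $M_1$. Hence $w=0$ and $g=0$.

The Dirichlet-to-Neumann maps of $H_j-k^2$ on $\Gamma$ are symmetric and agree on these traces, so they are equal. By analytic continuation in $k$ and Laplace transform, the maps for the wave equation are equal for all times. We apply the theorem above. The isometry is the restriction of a Euclidean motion that fixes $\Gamma$ pointwise, so it is the identity. The bundle isomorphism is a function $\gamma$ of modulus one, equal to one near $\Gamma$, and we extend it by one. \bull

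\begin{theorem}\label{main}{\bf (Uniqueness from the Cross Section)}
Let $(K_j,A_j,V_j)$, $j=1,2$, satisfy Assumption \ref{sys}. Suppose that $V_1\ge0$, or that the first system has a finite nonzero scattering length. Then the following are equivalent.
\begin{enumerate}
\item $\sigma_1=\sigma_2$ on some nonempty open subset of $(0,\infty)\times\Sp\times\Sp$.
\item The second system is gauge equivalent to a translate of the first. That is, after a translation, $K_1=K_2$, $V_1=V_2$, $B_1=B_2$, and $\Phi_1(c)=\Phi_2(c)$ modulo $2\pi$ for every closed curve $c\subset\Lambda$.
\end{enumerate}
\end{theorem}

\pf We saw in Subsection 3.1 that 2 implies 1. Suppose that 1 holds. By analyticity $\sigma_1\equiv\sigma_2$. If the first system is trivial, then $f_1=f_2=0$. Otherwise it satisfies Assumption \ref{nz}, by hypothesis or by Lemma \ref{pos}, and Propositions \ref{alt}, \ref{sign}, \ref{rat} and \ref{const} give $f_1=f_2$ after a translation. In both cases Proposition \ref{bc} applies. \bull

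\begin{corollary}
A real potential in $C_0^\infty(\R^3)$ that is nonnegative, or that has a finite nonzero scattering length, is determined up to a translation by its cross section, among all real potentials in $C_0^\infty(\R^3)$. Every sound-soft obstacle, that is, every system with $A=V=0$, is determined up to a translation by its cross section.
\end{corollary}

\begin{theorem}\label{one}{\bf (One Energy)}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $k>0$, and let $K_1,K_2$ be nonempty sound-soft obstacles of diameter at most $\varepsilon_0/k$. If $\sigma_1(k,\cdot,\cdot)=\sigma_2(k,\cdot,\cdot)$, then $K_2$ is a translate of $K_1$.
\end{theorem}

\pf By translation and scaling we may assume that both obstacles lie in the closed unit ball and that $k\le\varepsilon_0$. Let $K$ be one of them. Its scattering length is its capacity, and $0<a\le1$. Let $G_k$ be the single layer operator on $\partial K$. Give $H^{-1/2}(\partial K)$ the norm $(G_0\mu,\mu)^{1/2}$. The dual norm $\|g\|_*$ is the least value of $\|\nabla\tilde g\|_{L^2(\R^3)}$ over the extensions $\tilde g$ of $g$ that vanish at infinity, and $\|1\|_*^2=4\pi a$.

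If $g$ is smooth on $\R^3$, its product with a fixed cutoff and with the equilibrium potential of $K$ is such an extension. By Hardy's inequality $\|g\|_*\le C\sqrt a\,\|g\|_{C^1(|x|\le2)}$. Hence $\|e_{k\omega}-1\|_*\le Ck\sqrt a$ for $\omega\in\Sp$. Moreover $\|G_k-G_0\|\le Ck$ in these norms, because $R_0(k):H^{-1}_{\rm comp}\to H^1_{\rm loc}$ is entire. The constants are independent of $K$. Therefore
$$
f(k,\omega,\omega')=-\frac1{4\pi}\big(G_k^{-1}e_{k\omega'},e_{k\omega}\big)=-a\,(1+O(k)),
$$
uniformly in $K$. As $|f_1|=|f_2|$, we have $a_2=a_1(1+O(k))$, and Lemma \ref{phase} applies if $\varepsilon_0$ is small.

Thus \eqref{plus} holds at this $k$, with $h=f_2(k,\cdot,\omega_0)/f_1(k,\cdot,\omega_0)$ meromorphic on $Q$. A zero or a pole of $h$ would give an invisible vector $q$ for one of the obstacles. The corresponding solution would equal $e_q$ in all of $\Lambda$, and it could not vanish on $\partial K$. So $h$ is holomorphic and has no zeros. By Lemma \ref{expo} it is a constant times $e^{-iky\cdot\omega}$, and $y$ is real because $|h|=1$ on $\Sp$. After a translation $f_1(k,\cdot,\cdot)=f_2(k,\cdot,\cdot)$. By Schiffer's theorem (Theorem 5.1 of \cite{ck}), two sound-soft obstacles with the same amplitude at one energy, for all directions, are equal. \bull

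\section{The Aharonov-Bohm Effect and the Tonomura et al.\ Experiments}

We call a system a {\it shielded magnet} if $K\ne\emptyset$, $B=0$ and $V=0$. Let $c_1,\dots,c_m$ be a basis of $H_1(\Lambda;\Z)$. For a given obstacle, the shielded magnets are classified up to gauge by
$$
\Phi=(\Phi(c_1),\dots,\Phi(c_m))\in(\R/2\pi\Z)^m .
$$
We denote the cross section by $\sigma_\Phi$.

\begin{theorem}\label{thab}
A shielded magnet is determined by its cross section among all systems, up to translation and gauge. For a fixed obstacle the following holds.
\begin{enumerate}
\item If $\Phi\ne\Phi'$ in $(\R/2\pi\Z)^m$, then $\sigma_\Phi(k,\cdot,\cdot)\ne\sigma_{\Phi'}(k,\cdot,\cdot)$ for all $k$ outside a discrete subset of $(0,\infty)$.
\item The reciprocity law $\sigma_\Phi(k,\omega,\omega')\equiv\sigma_\Phi(k,-\omega',-\omega)$ holds if and only if every flux is a multiple of $\pi$.
\end{enumerate}
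\end{theorem}

\pf The first statement is Theorem \ref{main} with $V_1=0$. The only translation that maps $K$ onto itself is the identity. Hence $\sigma_\Phi\not\equiv\sigma_{\Phi'}$ if $\Phi\ne\Phi'$, and 1 follows by analyticity in $k$. Complex conjugation changes $A$ into $-A$. Together with \eqref{sym}, this gives $f_{-\Phi}(k,\omega,\omega')=f_\Phi(k,-\omega',-\omega)$. So reciprocity means that $\sigma_\Phi\equiv\sigma_{-\Phi}$, and by 1 this holds exactly when $2\Phi=0$ modulo $2\pi$. \bull

The magnets of Tonomura et al.\ \cite{to1,to2} correspond to a solid torus, with $m=1$. In \cite{to2} a superconducting layer forced the flux to be a multiple of $\pi$, and these are precisely the reciprocal values in Theorem \ref{thab}. The cross section of the infinite straight solenoid of zero radius in \cite{ab} depends on the flux only through $\sin^2(\Phi/2)$. For a bounded magnet, in contrast, the angular distribution of the scattered electrons determines $\Phi$ modulo $2\pi$, sign included, together with the shape of the magnet. This remains true for magnets with holes that no straight line can cross.

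\begin{thebibliography}{99}
\small
\bibitem{ab} Y. Aharonov and D. Bohm, Significance of electromagnetic potentials in the quantum theory, Phys. Rev. {\bf 115} (1959), 485--491.
\bibitem{bw} M. Ballesteros and R. Weder, High-velocity estimates for the scattering operator and Aharonov-Bohm effect in three dimensions, Comm. Math. Phys. {\bf 285} (2009), 345--398; arXiv:0711.2569.
\bibitem{cs} K. Chadan and P. C. Sabatier, Inverse Problems in Quantum Scattering Theory, 2nd ed., Springer, 1989.
\bibitem{ch} T. Christiansen, Spectral asymptotics for compactly supported perturbations of the Laplacian on $\R^n$, Comm. Partial Differential Equations {\bf 23} (1998), 933--948.
\bibitem{ck} D. Colton and R. Kress, Inverse Acoustic and Electromagnetic Scattering Theory, 3rd ed., Springer, 2013.
\bibitem{cr} J. H. Crichton, Phase-shift ambiguities for spin-independent scattering, Nuovo Cimento A {\bf 45} (1966), 256--258.
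\bibitem{dz} S. Dyatlov and M. Zworski, Mathematical Theory of Scattering Resonances, Amer. Math. Soc., 2019.
\bibitem{ew} V. Enss and R. Weder, The geometrical approach to multidimensional inverse scattering, J. Math. Phys. {\bf 36} (1995), 3902--3921.
\bibitem{es} G. Eskin, Aharonov-Bohm effect revisited, arXiv:1504.04784.
\bibitem{eio} G. Eskin, H. Isozaki and S. O'Dell, Gauge equivalence and inverse scattering for Aharonov-Bohm effect, arXiv:0809.3291.
\bibitem{gi} P. B. Gilkey, Invariance Theory, the Heat Equation, and the Atiyah-Singer Index Theorem, 2nd ed., CRC Press, 1995.
\bibitem{he} S. Helgason, The Radon Transform, 2nd ed., Birkh\"auser, 1999.
\bibitem{ho} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
\bibitem{kh} N. N. Khuri, Analyticity of the Schr\"odinger scattering amplitude and nonrelativistic dispersion relations, Phys. Rev. {\bf 107} (1957), 1148--1156.
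\bibitem{kl} M. V. Klibanov, Phaseless inverse scattering problems in three dimensions, SIAM J. Appl. Math. {\bf 74} (2014), 392--410.
\bibitem{kr} R. Kress and W. Rundell, Inverse obstacle scattering with modulus of the far field pattern as data, in: Inverse Problems in Medical Imaging and Nondestructive Testing, Springer, 1997, 75--92.
\bibitem{kop} Y. Kurylev, L. Oksanen and G. P. Paternain, Inverse problems for the connection Laplacian, J. Differential Geom. {\bf 110} (2018), 457--494; arXiv:1509.02645.
\bibitem{lz} X. Liu and B. Zhang, Unique determination of a sound-soft ball by the modulus of a single far field datum, J. Math. Anal. Appl. {\bf 365} (2010), 619--624.
\bibitem{maj} A. Majda, High frequency asymptotics for the scattering matrix and the inverse problem of acoustical scattering, Comm. Pure Appl. Math. {\bf 29} (1976), 261--291.
\bibitem{ma} A. Martin, Construction of the scattering amplitude from the differential cross-sections, Nuovo Cimento A {\bf 59} (1969), 131--152.
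\bibitem{me} R. B. Melrose, Geometric Scattering Theory, Cambridge University Press, 1995.
\bibitem{ne} R. G. Newton, Determination of the amplitude from the differential cross section by unitarity, J. Math. Phys. {\bf 9} (1968), 2050--2055.
\bibitem{no} R. G. Novikov, Explicit formulas and global uniqueness for phaseless inverse scattering in multidimensions, J. Geom. Anal. {\bf 26} (2016), 346--359.
\bibitem{sz} A. S\'a Barreto and M. Zworski, Existence of resonances in three dimensions, Comm. Math. Phys. {\bf 173} (1995), 401--415.
\bibitem{to1} A. Tonomura et al., Observation of Aharonov-Bohm effect by electron holography, Phys. Rev. Lett. {\bf 48} (1982), 1443--1446.
\bibitem{to2} A. Tonomura et al., Evidence for Aharonov-Bohm effect with magnetic field completely shielded from electron wave, Phys. Rev. Lett. {\bf 56} (1986), 792--795.
\bibitem{xzz} X. Xu, B. Zhang and H. Zhang, Uniqueness in inverse scattering problems with phaseless far-field data at a fixed frequency, SIAM J. Appl. Math. {\bf 78} (2018), 1737--1753.
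\end{thebibliography}
\end{document}
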